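\documentclass[11pt]{article}
\usepackage[a4paper, margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\tO}{\tilde O}
\newcommand{\cB}{\mathcal B}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\vol}{\operatorname{vol}}

\title{Maximum Cardinality Matching in $\tO(m+n^{3/2})$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a maximum matching in a general graph with $n$ vertices and $m$ edges can be found in expected $\tO(m+n^{3/2})$ time. This is linear up to logarithmic factors whenever $m\ge n^{3/2}$. It improves the $n^{2+o(1)}$ bound of Li, Li and Zhang at every density, and the $m^{1+o(1)}$ bound of OpenAI for $m\ge n^{3/2}$.
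\end{abstract}

\section{Introduction}

Bipartite matching has become faster along with maximum flow. Van den Brand et al.~\cite{BLN20} solved it in $\tO(m+n^{3/2})$ time, Chen et al.~\cite{CKL22} in $m^{1+o(1)}$ time, and Wice~\cite{Wic26} very recently in $\tO(m)$ time. Here $\tO$ hides powers of $\log n$. For general graphs, the bounds $O(m\sqrt n)$~\cite{MV80} and $O(n^\omega)$~\cite{MS04} stood essentially unchanged until this year, when Li, Li and Zhang~\cite{LLZ26} obtained $n^{2+o(1)}$ and OpenAI~\cite{OAI26} obtained $m^{1+o(1)}$. Neither new bound is within a polylogarithmic factor of linear, at any density. We reach such a bound on all moderately dense graphs.

\begin{theorem}\label{thm:main}
There is a Las Vegas algorithm that finds a maximum matching of a simple graph with $n$ vertices and $m$ edges in expected $\tO(m+n^{3/2})$ time.
\end{theorem}

The algorithm is a reduction to flow problems on sparse networks.

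\begin{theorem}\label{thm:reduction}
A maximum matching can be found in expected $\tO(m+n^{3/2})$ time plus $\tO(\sqrt n)$ minimum-cost flow computations, each on a network of size $\tO(n)$ with polynomially bounded integer data.
\end{theorem}

Theorem~\ref{thm:main} follows by using the algorithm of~\cite{Wic26} for these computations. With the earlier algorithm of~\cite{CKL22} the time is $\tO(m)+n^{3/2+o(1)}$. We do not obtain the ideal bound of $\tO(m)$ at all densities: for $m\le n^{3/2-\Omega(1)}$ the algorithm of~\cite{OAI26} remains faster than ours. Unlike~\cite{LLZ26}, we do not treat general skew-symmetric flows.

\subsection{Technical Overview}

Suppose that about $K$ augmentations remain. The algorithm of~\cite{LLZ26}, building on~\cite{Li26}, searches a sparse subgraph. When the search is stuck, it samples a weighted edge from the obstructing cut. A useful edge extends the search, and a useless one loses weight. Two costs make this quadratic. The blossoms are rebuilt for each augmentation, and taking their internal edges out of the sampler costs $n^2/K$ each time. Moreover, each of up to $n/2$ augmentations needs a search of its own.

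To remove the first cost, we keep blossoms from one augmentation to the next. We adopt the state used in~\cite{OAI26}: a bipartite graph between blossoms and inner vertices, in which smallest tight sets are contracted and a debt measures how far the Hall surplus falls short of a margin proportional to size. We label a new vertex only if this does not increase the debt. Then $O(K)$ augmentations cause only $O(n)$ label changes, and we can afford to read all edges of a vertex at each change. Sampling is needed only for the bipartite edges. We do not use the dynamic data structures or the main theorem of~\cite{OAI26}.

When $K\le\sqrt n$, we can afford $O(K)$ searches, so each must make a constant amount of progress. However, the margins are certified by a fractional assignment whose values can be as small as about $K/n$. We show that if this assignment is supported on a forest, the search may ignore all values below $1/4$ and still stop only at cuts that a maximum matching crosses in the useful direction. Rounding on a forest is a familiar idea from scheduling~\cite{LST90}.

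When $K>\sqrt n$, we remove the second cost by working in $\tO(n/K)$ batches. Each batch either makes $\Omega(K)$ changes to the state or reweights a whole cut. The supermartingale of~\cite{LLZ26}, used there to keep weights bounded, now drops by $K$ in expectation at every reweighting, and so bounds their number. For this we also let weights rise above their initial value, and control them by a multiplicative-weights argument in the spirit of~\cite{Ass24}.

\section{Preliminaries}

\subsection{Graph Notation}

We write $\opt$ for the size of a maximum matching of $G=(V,E)$, and fix one such matching $M^*$ for the analysis. We assume that $n$ exceeds a suitable constant. A graph is \emph{factor-critical} if deleting any one vertex leaves a graph with a perfect matching. A graph is a \emph{$\phi$-expander} if every vertex set $T$ has at least $\phi\min\{\vol(T),\vol(\overline T)\}$ edges to its complement, where $\vol$ is the sum of degrees.

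\begin{observation}\label{obs:degree}
We may assume that the maximum degree $\Delta$ satisfies $n\Delta=O(m+n)$.
\end{observation}

\begin{proof}
Let $d=\max\{1,\lceil m/n\rceil\}$. Replace each vertex $v$ by $k_v=\max\{1,\lceil\deg(v)/d\rceil\}$ copies, each taking at most $d$ of its edges, and join consecutive copies by paths of length two. The new graph has at most $5n$ vertices and degrees at most $d+2$. Any matching of $G$ extends by $\sum_v(k_v-1)$ path edges. Conversely, if a matching of the new graph has $j_v$ original edges at the copies of $v$, it has at most $k_v-\max\{1,j_v\}$ path edges there. Dropping the path edges and all but one original edge at each $v$ loses at most $\sum_v(k_v-1)$ edges and leaves a matching of $G$.
\end{proof}

\subsection{Basic Tools}

\begin{theorem}[{\cite[Theorem 2.1]{Wic26}}]\label{thm:flow}
An integral minimum-cost flow in a network of size $s$ with integer data of magnitude at most $W$ can be found in expected time $s\log^{O(1)}(s+W)$.
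\end{theorem}

\begin{theorem}[Dynamic expander decomposition \cite{BBP22}, based on \cite{SW19}]\label{thm:expander}
For some $\phi=1/\log^{O(1)}n$, one can maintain a partition of the edges of an $n$-vertex graph into $\phi$-expanders whose vertex counts sum to $\tO(n)$. Each edge insertion or deletion takes $\tO(1)$ amortized time, including the time to list the changes to the partition. The guarantees hold with high probability against an adaptive adversary.
\end{theorem}

We also use three classical near-linear time routines. The first finds one augmenting path in a general graph or shows that none exists~\cite{Edm65,GT85}. The second computes dominators in a digraph~\cite{LT79}. The third takes nonnegative values on the edges of a bipartite graph and makes their support a forest, preserving the sum at each vertex. It does so by shifting values around cycles with dynamic trees~\cite{ST83}.

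\begin{lemma}\label{lem:drift}
Let $\Psi\ge0$ be a random process that starts at $0$ and has a bounded number of steps. Suppose that its change in step $t$ is the sum of a nonnegative \emph{deposit} and a term with conditional expectation at most $-d_t\le0$. If the deposits always total at most $C$, then $\Pr[\max\Psi\ge100C]\le1/100$ and $\mathbb E\sum_td_t\le C$.
\end{lemma}

\begin{proof}
The process $\Psi+C-(\text{deposits so far})$ is a nonnegative supermartingale that starts at $C$. Ville's maximal inequality gives the first claim, and taking expectations gives the second.
\end{proof}

\section{Augmenting with Persistent Blossoms}

Our algorithm repeats the following \emph{phase}. Running times in this section exclude the flow computations, all of which are of the kind described in Theorem~\ref{thm:reduction}.

\begin{lemma}\label{lem:phase}
Given a matching $M_0$ and an integer $1\le K\le n$, we can compute a matching $M$ with $|M|\ge|M_0|$ such that, with probability at least $1/2$,
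\[|M|\ge\min\{|M_0|+K/32,\ \opt-K\}.\]
This takes $\tO(m+n^{3/2})$ time and $\tO(\sqrt n)$ flow computations.
\end{lemma}

We first deduce the main results from it.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:reduction}]
Start with the empty matching. For $K=2^{\lfloor\log_2n\rfloor},\ldots,2,1$, run $\Theta(\log n)$ phases. If $\opt-|M|\le2K$, then $32$ successful phases give $\opt-|M|\le K$. So with probability at least $1-1/n$ we end with $\opt-|M|\le1$. Now find augmenting paths one at a time until none exists. This takes $O(1)$ searches in expectation and always gives a maximum matching. Theorem~\ref{thm:reduction} follows, and Theorem~\ref{thm:flow} gives Theorem~\ref{thm:main}.
\end{proof}

\subsection{States and their operations}

\begin{definition}
A \emph{state} partitions $V$ into a set $I$ of \emph{inner} vertices, a family $\cB$ of \emph{blossoms}, a set of \emph{idle} vertices with a given perfect matching, and a set $Q$ of \emph{discarded} vertices. Each blossom induces a factor-critical graph, and its vertices are \emph{outer}. An edge at an outer vertex is an \emph{arc} if its other end is inner, a \emph{frontier edge} if its other end is idle, and a \emph{bridge} if its other end is in a different blossom.

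The state also has a set $H$ of arcs and an \emph{assignment} $\mu\subseteq H$ that matches all inner vertices to distinct blossoms. Blossoms not used by $\mu$ are \emph{free}.
\end{definition}

A state represents a matching $M$ that misses $Q$ and one vertex of each free blossom, so
\begin{equation}\label{eq:size}
n-2|M|=|\cB|-|I|+|Q|.
\end{equation}
Initially, the vertices missed by $M_0$ are singleton blossoms and all others are idle. An edge that stops being an arc is removed from $H$.

For $D\subseteq\cB$, an inner vertex is \emph{captive} in $D$ if all its arcs in $H$ lead to $D$. Let $h(D)$ be $|D|$ minus the number of captive vertices. By Hall's theorem,
\begin{equation}\label{eq:hall}
\text{some assignment in $H$ leaves all of $\mathcal X\subseteq\cB$ free}
\iff h(D)\ge|D\cap\mathcal X|\text{ for all }D.
\end{equation}
We call such a set $\mathcal X$ \emph{independent}. The independent sets form a matroid, the dual of a transversal matroid.

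Let $\Gamma$ be the digraph on $\cB$ with $X\to Y$ if the inner vertex assigned to $X$ has an arc in $H$ to $Y$. The \emph{border} of $D$ consists of the blossoms of $D$ that are free or have an out-neighbor outside $D$. Every captive vertex is assigned into $D$, so $h(D)$ is the size of the border. We call $D$ \emph{tight} if $h(D)=1$. The state is \emph{clean} if $h(D)\ge1$ for all nonempty $D$, or equivalently, if every blossom can reach a free one in $\Gamma$.

We use five operations.
\begin{itemize}
\item \emph{Grow} along a frontier edge $ua$, where $a$ is idle and matched to $b$. Make $a$ inner and $\{b\}$ a blossom, add $ua$ and $ba$ to $H$, and add $ba$ to $\mu$.
\item \emph{Contract} the smallest tight set that contains both ends of a bridge, in a clean state. Its blossoms and captive vertices become one blossom.
\item \emph{Augment} along a bridge between two free blossoms. Match their union perfectly and make it idle.
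\item \emph{Discard} one vertex of a free blossom. Match the rest perfectly and make it idle.
\item \emph{Release} the set $T$ of blossoms that cannot reach a free one in $\Gamma$. Since $h(T)=0$, the assignment $\mu$ extends to a perfect matching of $T$ and its captive vertices. Make them all idle.
\end{itemize}
Augmenting increases $|M|$ by one, and the other operations preserve it. Releasing makes the state clean. Growing and adding arcs to $H$ keep it clean. The next lemma justifies contraction.

\begin{lemma}\label{lem:contract}
In a clean state, let a bridge join blossoms $X$ and $Y$. If $\{X,Y\}$ is dependent, there is a smallest tight set $U\supseteq\{X,Y\}$, and contracting it gives a clean state. A dependent pair whose members remain in different blossoms stays dependent.
\end{lemma}

\begin{proof}
By \eqref{eq:hall} some tight set contains $X$ and $Y$. The function $h$ is submodular, so in a clean state the intersection of two such sets is tight. Hence there is a smallest one, $U$. Let $C$ be its set of captive vertices, so $|C|=|U|-1$. Write $N(\cdot)$ for neighborhoods in $H$. Cleanness gives $|N(C')|\ge|C'|+1$ for nonempty $C'\subseteq C$. Thus $C$ can be matched onto $U-Z$ for every $Z\in U$.

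For $a\in C$, the set $C-a$ can be matched onto $U-X-Y$. Otherwise some nonempty $C'\subseteq C-a$ has $X,Y\in N(C')$ and $|N(C')|=|C'|+1$, and $N(C')$ is a tight set smaller than $U$. Adding the bridge gives a matching that misses only $a$. So the graph on $U\cup C$ is factor-critical, and it remains so when its blossoms are expanded.

After the contraction, every set has the same value of $h$ as its preimage, so the state is clean. Finally, an assignment after the contraction extends to one before it by matching $C$ onto $U-Z$. If the new blossom is free, we may choose any $Z\in U$. This proves the last claim.
\end{proof}

\subsection{Debt and allocations}

Give each blossom the weight $w(X)=(|X|+1)/2$. Weights add up under contraction, and $w(\cB)\le n$. Put
\[\rho=\frac1{8\lceil n/K\rceil},\qquad \Phi=\max_{D\subseteq\cB}\bigl(\rho w(D)-h(D)\bigr).\]
We call $\Phi$ the \emph{debt}. It is nonnegative, is initially zero, and does not depend on $\mu$. Note that $\rho n\le K/8$.

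An \emph{allocation} consists of nonnegative values $x_e$ for $e\in H$ and $\sigma_X,q_X$ for $X\in\cB$. The values $x_e$ sum to one at each inner vertex, and
\[x(X)+\sigma_X+q_X=1,\qquad q_X\le\rho w(X)\qquad(X\in\cB),\]
where $x(X)$ is the sum over the arcs at $X$. We call $\sigma_X$ the \emph{surplus} and $\rho w(X)-q_X$ the \emph{shortfall} of $X$. We view $\sigma_X$ as the value of an edge joining $X$ to an extra vertex $r$. The \emph{support} is the bipartite graph of edges with positive value.

A \emph{residual path} starts at $r$. It may go from $r$ or an inner vertex to a blossom along an edge of the support, and from a blossom to an inner vertex along any arc of $H$. Decreasing the edges of the first kind and increasing those of the second moves surplus to the last blossom of the path.

\begin{lemma}\label{lem:debt}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item The least total shortfall of an allocation is $\Phi$. One flow computation finds an optimal allocation.
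\item Under contraction, adding up the values $\sigma_X$ and the values $q_X$ of the merged blossoms gives an allocation with the same total shortfall. If the support was a forest, it remains one.
\item Removing a free blossom $X$ changes $\Phi$ by at most $1-\rho w(X)$. Releasing $T$ changes $\Phi$ by at most $-\rho w(T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Every allocation has $q(D)\le|D|-x(D)\le h(D)$, so its total shortfall is at least $\Phi$. Start from the allocation given by $\mu$, with $q=0$, and move as much surplus as possible into $q$ by a maximum flow. Let $D$ be the set of blossoms that no residual path then reaches. Blossoms outside $D$ have no shortfall. Blossoms in $D$ have no surplus and receive positive values only from captive vertices. Thus $q(D)=h(D)$, and the total shortfall is $\rho w(D)-h(D)\le\Phi$.

(ii) Let $U$ be the tight set and $C$ its captive vertices. The equations of $U$ sum to $|U|$, of which $C$ contributes $|U|-1$. This gives the equation of the new blossom. In each component of the support induced on $U\cup C$, the number of blossoms minus the number of inner vertices equals its total $q$ plus the value of the edges leaving it. These nonnegative integers sum to one. So at most one component has edges leaving it, and no cycle is created.

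(iii) The new function is $h'(D)=h(D+X)-1$ in the first case and $h'(D)=h(D\cup T)$ in the second.
\end{proof}

To \emph{reset} the state, we release, compute an optimal allocation, and make its support a forest. We then delete from $H$ everything except the support, $\mu$, and the arcs that define a spanning forest of $\Gamma$ directed towards the free blossoms. This deletion keeps the state clean, does not change $\Phi$, and leaves $|H|=O(n)$.

\subsection{The full algorithm}

Arcs outside $H$ are handled by an \emph{arc oracle}, which is told of every arc that appears or disappears. An arc \emph{leaves} a vertex set $S$ if only its outer end is in $S$, and \emph{enters} $S$ if only its inner end is in $S$. The oracle has three procedures, described in Section~\ref{sec:oracle}.
\begin{itemize}
\item $\textsc{Find}(S)$ returns an arc leaving $S$, or gives up.
\item $\textsc{Sample}()$ returns $\tO(n)$ arcs.
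\item $\textsc{Toggle}(S)$ updates the oracle's weights, or gives up. It requires that the arcs have not changed since the last sample and that no arc of that sample leaves $S$.
\end{itemize}
For $R\subseteq\cB$ and $A\subseteq I$, let $S(R,A)$ be the union of $A$ and the blossoms in $R$.

A phase consists of search rounds if $K\le\sqrt n$, and of batch rounds otherwise. It stops and outputs the current matching as soon as it has made at least $K/32$ augmentations or the oracle gives up.

\paragraph{Search round.} Reset, and set $R=A=\emptyset$. While the total shortfall of $R$ is less than $1/4$, take the first applicable step.
\begin{enumerate}[label=(S\arabic*)]
\item If an edge of value at least $1/4$ joins $A\cup\{r\}$ to a blossom outside $R$, add that blossom to $R$. If an arc of $H$ joins $R$ to an inner vertex outside $A$, add that vertex to $A$.
\item If a blossom of $R$ has a frontier edge, grow along it. Give the new arc of $\mu$ value one, and set the other new values to zero. Add the new inner vertex to $A$ and the new blossom to $R$.
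\item Suppose a blossom of $R$ has a bridge. If its two blossoms are dependent, contract, remove the merged parts from $R$ and $A$, and add the new blossom to $R$. Otherwise change $\mu$ to make both free, augment, and end the round.
\item Add the arc returned by $\textsc{Find}(S(R,A))$ to $H$.
\end{enumerate}

\paragraph{Batch round.} Throughout the phase we maintain a maximal set $P$ of vertex-disjoint bridges.
\begin{enumerate}[label=(B\arabic*)]
\item Reset. If $|P|\ge K/32$, apply Lemma~\ref{lem:bridges} below and end the round.
\item Add $\textsc{Sample}()$ to $H$. Give each blossom a \emph{reserve} of capacity $\rho$, which is an extra term in its equation. By a maximum flow, move as much surplus as possible into the reserves, keeping $q$ fixed. Let $R_0$ and $A$ be the blossoms and inner vertices that residual paths then reach.
\item Each blossom of $R_0$ in turn \emph{picks} one frontier edge to an idle matched pair that has not yet been picked, if it has such an edge. Let $R\subseteq R_0$ be the blossoms that pick nothing.
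\item If fewer than $K/32$ edges were picked, call $\textsc{Toggle}(S(R,A))$.
\item Grow along all picked edges.
\end{enumerate}
The call in (B4) is legal, since every arc of $H$ at $R_0$ leads to $A$. The next lemma uses a random prefix, as in the analysis of parallel greedy algorithms~\cite{BFS12}.

\begin{lemma}\label{lem:bridges}
After a reset, we can make at least half of the edges in $P$ cease to be bridges, by some number $k\ge0$ of augmentations, followed by at most $3k$ discards, a release, and contractions. Choosing these operations takes $\tO(n)$ time and $O(1)$ flow computations in expectation.
\end{lemma}

\begin{proof}
Order $P$ randomly as $e_1,e_2,\ldots$, and list the blossoms at their ends in order of first appearance. Give the listed blossoms decreasing positive costs and all others cost zero. A minimum-cost assignment $\mu$ leaves free, among the listed blossoms, exactly the greedy independent set of the list. Let $\mathcal Y_j$ be the part of this set chosen from the ends of $e_1,\ldots,e_j$.

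Call a bridge \emph{$j$-open} if adding its two blossoms to $\mathcal Y_j$ increases the rank by two. A $(j+1)$-open bridge is $j$-open, and none of $e_1,\ldots,e_j$ is $j$-open. To find the $j$-open bridges, delete $\mathcal Y_j$ from $\Gamma$. By \eqref{eq:hall} and the description of $h$ by borders, a bridge is $j$-open exactly when both its blossoms remain, both can reach a free blossom, and no single blossom lies on all such paths from both. One dominator computation decides this for all of $P$. By binary search, find the least $t$ for which at most half of $P$ is $t$-open.

For $j<t$, call $e_{j+1}$ a \emph{success} if it is $j$-open, and a \emph{failure} otherwise. Given $e_1,\ldots,e_j$, success has probability at least $1/2$. Since $\frac12\cdot\frac32+\frac12\cdot(\frac23)^3<1$, the quantity
\[(3/2)^{\#\text{failures}-3\cdot\#\text{successes}}\]
is a supermartingale. So with probability at least $1/3$ there are at most three times as many failures as successes. Repeat the ordering until this holds.

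A success contributes both its blossoms to $\mathcal Y_t$, and a failure at most one. Augment along the successes, discard a vertex from each other blossom of $\mathcal Y_t$, and release. Each edge of $P$ that was not $t$-open has now stopped being a bridge or joins a dependent pair. By Lemma~\ref{lem:contract}, we can contract for these edges one after another. The tight sets are found by Lemma~\ref{lem:implement}.
\end{proof}

\subsection{Debt bound on the number of operations}

A \emph{label change} is a change of one vertex between the types idle, inner, outer and discarded. We do not count the augmentations that end the phase, since they can be made while writing the output.

\begin{lemma}\label{lem:count}
A phase makes $O(n)$ label changes. It has $O(K)$ search rounds, or $O(n\log n/K)$ batch rounds other than those that call \textsc{Toggle}. In total, $O(n\log n)$ edges are removed from $P$.
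\end{lemma}

\begin{proof}
We first show that the growing done in a round does not increase the debt.

In a batch round, every blossom of $R_0$ has a full reserve, because the flow in (B2) is maximum. When we grow along $ua$ and create the blossom $\{b\}$, we spend the reserve by setting $x_{ua}=\rho$, $x_{ba}=1-\rho$ and $q_{\{b\}}=\rho$. Unused reserves become surplus. The total shortfall is the same as after the reset.

In a search round, every member of $R\cup A$ is reached by a residual path whose decreasing edges have value at least $1/4$. Contraction preserves this, since the neighbors of a captive vertex on such a path lie in the contracted set. Suppose the round grows $\gamma$ times, and let $s$ be the shortfall of $R$ at its end, before any augmentation. Each growth adds $\rho$ to the shortfall of $R$, which never decreases, so $\rho\gamma\le s$. Also $\rho\gamma\le1/4$, since $1/4$ is a multiple of $\rho$ and we grow only while the shortfall is below $1/4$. We can send $\min\{s,1/4\}$ units from $r$ along a tree of these paths into the values $q_X$. Hence, between the reset and this moment, $\Phi$ changes by at most
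\begin{equation}\label{eq:round}
\rho\gamma-\min\{s,1/4\}\le0.
\end{equation}

There are fewer than $K/32$ augmentations and at most three times as many discards. So fewer than $K$ free blossoms are removed. Let $W$ be the total weight of all removed and released blossoms. Since $\Phi$ starts at zero and stays nonnegative, Lemma~\ref{lem:debt} gives $\rho W\le K$, so $W\le16n$. Each growth adds one unit of weight, and the weight present is at most $n$. We therefore grow at most $17n$ times. A vertex that stops being idle changes its label at most twice more before it is idle again or discarded, so there are $O(n)$ label changes.

By \eqref{eq:round}, the number of search rounds that end with $s\ge1/4$ is at most $4(17\rho n+K)=O(K)$. Every other search round augments or is the last one.

An edge is removed from $P$ either when one of its ends changes label or when both ends join the same blossom. In the second case, the blossom of one end at least doubles in size. This happens to a vertex at most $\log_2n$ times while it stays outer. Since the edges of $P$ are vertex-disjoint, there are $O(n\log n)$ removals. Finally, a batch round that does not call \textsc{Toggle} removes at least $K/64$ edges from $P$, grows at least $K/32$ times, or is the last one.
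\end{proof}

\subsection{A maximum matching crosses every queried cut}

Call a vertex set $S$ \emph{promising} if, among the edges of $M^*$ that are currently arcs, at least $K$ more leave $S$ than enter it.

\begin{lemma}\label{lem:promising}
As long as $|M|\le\opt-K$, every set passed to \textsc{Find} or \textsc{Toggle} is promising.
\end{lemma}

Define the \emph{loss} of $(R,A)$ as $\ell=|\cB\setminus R|-|I\setminus A|$. The main step is to show that ignoring small values in (S1) causes little loss.

\begin{lemma}\label{lem:loss}
Whenever step (S4) is taken, $\ell\le\frac32\rho n$.
\end{lemma}

\begin{proof}
The support is a forest by Lemma~\ref{lem:debt}(ii), since growing only adds an isolated edge. Root each of its trees, at $r$ if it contains $r$. Call $r$ and the members of $R\cup A$ \emph{reached}. Call a support edge \emph{crossing} if exactly one end is reached. As (S1) does not apply, every crossing edge joins $A\cup\{r\}$ to an unreached blossom and has value below $1/4$.

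Deleting the crossing edges splits the forest into reached and unreached \emph{parts}. Each crossing edge is the parent edge of one part. Let $c_0$ be the total value of the parent edges of unreached parts, and $c_1$ that of reached parts. For a part $F$, let $c(F)$ be the total value of the crossing edges at $F$.

In an unreached part $F$, the number of blossoms minus the number of inner vertices is $q(F)+c(F)$. This is a nonnegative integer, and it is at least one if $F$ has a parent edge. Summing gives
\[\ell=q(\cB\setminus R)+c_0+c_1,\qquad c_0\le\ell/4.\]
Now let $F$ be a reached part with a parent edge of value $y<1/4$. It does not contain $r$, so its number of inner vertices minus its number of blossoms is $c(F)-q(F)$. If this integer is at most zero, then $y\le q(F)$. Otherwise the child edges of $F$ have total value $c(F)-y\ge3/4$, and $y\le(c(F)-y)/3$. These child edges are counted in $c_0$, so $c_1\le q(R)+c_0/3$. Altogether
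\[\ell\le q(\cB)+\tfrac43c_0\le\rho n+\ell/3.\qedhere\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:promising}]
Let $S=S(R,A)$. Let $Z$ be a vertex set that meets every edge that has exactly one end in some blossom of $R$ and is not an arc. Each blossom has odd size, so it contains a vertex that $M^*$ misses or matches outside it. At most $n-2\,\opt$ blossoms contain a missed vertex, and the edges of $M^*$ that meet $Z$ touch at most $2|Z|$ blossoms. So at least $|R|-2|Z|-(n-2\,\opt)$ arcs of $M^*$ have their outer end in $S$. At most $|A|$ have their inner end in $S$. By \eqref{eq:size}, the number leaving $S$ minus the number entering it is at least
\[|R|-|A|-2|Z|-(n-2\,\opt)=2(\opt-|M|)-(\ell+2|Z|+|Q|).\]
It remains to show that $\ell+2|Z|+|Q|\le K$.

In step (S4) we have $Q=\emptyset$ and may take $Z=\emptyset$, so Lemma~\ref{lem:loss} suffices.

In step (B4), let $\gamma<K/32$ be the number of picked edges. The blossoms outside $R_0$ have no surplus. They receive all the value of $I\setminus A$ and none from $A$. So $|\cB\setminus R_0|-|I\setminus A|$ is the total of their values $q_X$ and reserves, which is at most $2\rho n$. Hence $\ell\le K/4+\gamma$. Let $Z$ consist of $Q$, the ends of the edges in $P$, and the $2\gamma$ vertices of the picked pairs. Since $|P|<K/32$ and $|Q|<3K/32$,
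\[\ell+2|Z|+|Q|\le K/4+5\gamma+4|P|+3|Q|\le K/4+18K/32<K.\qedhere\]
\end{proof}

\subsection{An efficient arc oracle}\label{sec:oracle}

By Observation~\ref{obs:degree} and Lemma~\ref{lem:count}, at most $N=O(m+n)$ arcs are created in a phase, and $O(n)$ of these creations concern edges of $M^*$. In a search round the set $S(R,A)$ only grows, and each arc returned by \textsc{Find} enlarges it. So \textsc{Find} is called $O(nK)$ times.

\begin{lemma}\label{lem:oracle}
The oracle can be implemented so that it accepts $O(n\log n/K)$ calls to \textsc{Toggle} before giving up, and the following hold up to a failure event of probability $o(1)$. Its expected total time is $\tO(m+n^{3/2})$. The probability that it gives up although all sets passed to it were promising is at most $1/50$.
\end{lemma}

The random reweighting and the sampling from expanders below are adapted from~\cite{LLZ26,Li26}.

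\paragraph{Levels.} Let $L=\lceil10\log_2n\rceil$ and $p(\lambda)=\min\{1,2^{-\lambda}\}$. Each arc has an integer \emph{level} $\lambda\in[-L,L]$, which is zero when the arc is created. Its \emph{rate} is $p(\lambda-1)$. A \emph{cut arc} is one that leaves or enters the given set $S$. When we \emph{touch} an arc that leaves $S$, its level falls by one. When we touch an arc that enters $S$, its level rises by one with probability $p(\lambda)/p(\lambda-1)\ge1/2$. Moves out of $[-L,L]$ are omitted. Since levels start at zero and never exceed $L$,
\begin{equation}\label{eq:energy}
\#\text{rises}\le LN+\#\text{falls}.
\end{equation}

We apply Theorem~\ref{thm:expander} to the arcs of each level, and call the resulting expanders \emph{pieces}. The \emph{small side} of a piece is the side of $S$ with smaller volume in that piece. The procedures are as follows.
\begin{itemize}
\item \textsc{Find} repeatedly touches one cut arc, chosen with probability proportional to its rate. It returns the first one that leaves $S$.
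\item \textsc{Sample} draws, for every piece and every vertex in it, $\kappa$ independent uniform arcs of that piece at that vertex. Here $\kappa=\lceil400J\ln n/\phi\rceil$ and $J=\lceil\log_2n\rceil+1$.
\item \textsc{Toggle} touches each cut arc independently, with probability equal to its rate.
\end{itemize}

\begin{lemma}\label{lem:sample}
With probability at least $1-n^{-7}$, a sample has the following property for all $S$. If no sampled arc leaves $S$, then in each piece at most $1/20$ of the cut arcs leave $S$.
\end{lemma}

\begin{proof}
Fix a piece. For $0\le j<J$, let $V_j$ be its vertices of degree at least $2^j$, and let $E_j$ be its arcs whose smaller end-degree lies in $[2^j,2^{j+1})$. For nonempty $T\subseteq V_j$, let $F$ be either the arcs of $E_j$ that leave $T$ or those that enter $T$. If $|F|\ge\phi2^j|T|/(20J)$, then the draws at the ends of smaller degree miss $F$ with probability at most
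\[\exp(-\kappa|F|/2^{j+1})\le n^{-10|T|}.\]
By a union bound, with probability at least $1-n^{-7}$ the sample meets every such $F$ in every piece.

Suppose more than $1/20$ of the cut arcs of a piece leave $S$, and let $T'$ be its small side. Some $E_j$ contains a positive number, at least $\phi\vol(T')/(20J)$, of these arcs. Put $T=T'\cap V_j$, so $\vol(T')\ge2^j|T|$. These arcs are exactly the arcs of $E_j$ that leave $T$ if $T'\subseteq S$, and exactly those that enter $T$ otherwise. So one of them was sampled.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:oracle}]
The failure event is that Theorem~\ref{thm:expander} or Lemma~\ref{lem:sample} fails at some time. All processes below are stopped at that time. Define
\[g(\lambda)=\sum_{i=-L}^{\lambda-1}\frac1{p(i)},\qquad
\Psi=\sum_{\text{arcs }e\in M^*}g(\lambda_e),\]
and stop $\Psi$ also at the first set that is not promising. Then $\Psi\ge0$, and $g(\lambda)\ge2^\lambda$ for $\lambda\ge0$. Deleting an arc does not increase $\Psi$. Creations deposit $O(Ln)$ in total.

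In one step of \textsc{Find}, and in one call of \textsc{Toggle}, each cut arc is touched with probability $\eta$ times its rate, for a common $\eta>0$. For \textsc{Toggle}, $\eta=1$. Regard an omitted fall as a decrease of $g$ by one together with a deposit of one. Then the expected change of $g$ is $-\eta$ for an arc leaving $S$, and at most $\eta$ for an arc entering $S$. So for a promising set, apart from deposits,
\begin{equation}\label{eq:drift}
\text{the expected change of $\Psi$ is at most }-\eta K.
\end{equation}

\emph{Search rounds.} Each call of \textsc{Find} causes at most one fall or omitted fall. So the deposits total $O(Ln+nK)\le n^2$. By Lemma~\ref{lem:drift}, $\Psi$ stays below $n^3$ with probability at least $99/100$. While it does, a promising set is left by an arc of $M^*$ of rate at least $n^{-3}$. The arcs of level $L$ have total rate at most $2n^{-8}$. Hence each touch returns an arc or causes a rise with probability at least $1/4$.

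By \eqref{eq:energy}, returns and rises number at most some $N'=O(LN+nK)$. The expected number of touches made while all sets are promising and $\Psi<n^3$ is thus at most $4N'$. We give up if there is no cut arc, or after $400N'$ touches in the phase. Markov's inequality gives the claimed probability.

To choose a cut arc, pick a piece with probability proportional to its rate times the volume of its small side. Then pick a uniform arc-end in the small side, and start again unless its arc is a cut arc. Each cut arc has exactly one end in the small side, so the distribution is right. A trial succeeds with probability at least $\phi$. We keep the degrees on both sides of each piece, and the weights of the pieces, in balanced search trees. Since $S$ only grows within a round, this costs $\tO(n)$ per round plus $\tO(1)$ per change to a piece. The expected total time is $\tO(N'+nK)=\tO(m+n^{3/2})$.

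\emph{Batch rounds.} Let $C=O(Ln)$ bound the deposits from creations. We give up after $\lceil100C/K\rceil$ calls to \textsc{Toggle}. In one call, consider a piece of level $\lambda<L$ with $c$ cut arcs, and let $z=c\,p(\lambda-1)$. By Lemma~\ref{lem:sample}, it has at most $z/20$ falls and at least $19z/40$ rises in expectation.

Consider $\Omega=\sum_e2^{-\lambda_e}$, summed over all arcs. A fall from level $\lambda$ adds $2^{-\lambda}$ and a rise subtracts $2^{-\lambda-1}$. So each such piece changes $\Omega$ by at most zero in expectation. Creations and falls from level $L$ deposit at most $N+1$ in total. By Lemma~\ref{lem:drift}, with probability at least $99/100$ we have $\Omega<2^L$ throughout. In that case no arc reaches level $-L$, and no fall is omitted.

Stop $\Psi$ also when an arc reaches level $-L$. Its deposits then total at most $C$. By \eqref{eq:drift} and Lemma~\ref{lem:drift}, the expected number of calls to \textsc{Toggle} before it stops is at most $C/K$. Markov's inequality again gives the claimed probability.

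To run \textsc{Toggle}, select the arc-ends in each small side at the rate of their piece, using geometrically distributed skips, and touch the selected cut arcs. Besides $\tO(n)$ per call, a piece of level below $L$ costs $\tO(z/\phi)$ in expectation, which is $\tO(1)$ per expected rise. Over the whole phase, the expected number of selections at level $L$ is below one. Hence $\mathbb E[\#\text{falls}]\le\frac2{19}\mathbb E[\#\text{rises}]+1$, and \eqref{eq:energy} shows that both are $O(LN)$. By Lemma~\ref{lem:count} there are $O(n\log n/K)$ rounds. The expected total time is $\tO(N+n^2/K)=\tO(m+n^{3/2})$.
\end{proof}

\subsection{Running time of a phase}

\begin{proof}[Proof of Lemma~\ref{lem:phase}]
By Lemmas~\ref{lem:count} and~\ref{lem:oracle} there are $\tO(\sqrt n)$ rounds, and $|H|=\tO(n)$ in each. The work on $H$ takes $\tO(n)$ time and $O(1)$ flow computations per round in expectation. Here we use Lemma~\ref{lem:bridges}, and Lemma~\ref{lem:implement}(i) to find tight sets. Freeing two blossoms in (S3) takes two alternating searches in $H$. The flow problems become integral after multiplication by $1/\rho$.

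It remains to count the work on the other edges. At each label change we read the at most $\Delta$ edges of the vertex. We update the oracle, and the lists of frontier edges and bridges kept at each blossom. Lists are concatenated on contraction, and an outdated entry is deleted when it is first read. A frontier edge skipped in (B3) leads to a picked pair, so it can be charged to a label change in (B5). To keep $P$ maximal, we read the edges of a vertex when it becomes outer or loses its edge in $P$. By Lemma~\ref{lem:implement}(ii), matching a blossom that is removed or released costs $\tO(\Delta)$ per vertex, and so does writing the output. By Lemma~\ref{lem:count}, all this takes $\tO(n\Delta)=\tO(m+n)$ time.

If the time or the number of flow computations exceeds $100$ times its expected bound, we abandon the phase and return $M_0$. This has probability at most $1/50+o(1)$. Otherwise, the output is too small only if the oracle gives up while $|M|<\opt-K$. As $|M|$ never decreases, Lemma~\ref{lem:promising} then shows that all sets passed to the oracle were promising. By Lemma~\ref{lem:oracle}, this has probability at most $1/50+o(1)$.
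\end{proof}

\begin{thebibliography}{BBP+22}

\bibitem[Ass24]{Ass24} S. Assadi. A simple $(1-\varepsilon)$-approximation semi-streaming algorithm for maximum (weighted) matching. In \emph{SOSA}, 2024.

\bibitem[BBP+22]{BBP22} A. Bernstein, J. van den Brand, M. Probst Gutenberg, D. Nanongkai, T. Saranurak, A. Sidford, and H. Sun. Fully-dynamic graph sparsifiers against an adaptive adversary. In \emph{ICALP}, 2022. Full version: arXiv:2004.08432.

\bibitem[BFS12]{BFS12} G. E. Blelloch, J. T. Fineman, and J. Shun. Greedy sequential maximal independent set and matching are parallel on average. In \emph{SPAA}, 2012.

\bibitem[BLN+20]{BLN20} J. van den Brand, Y. T. Lee, D. Nanongkai, R. Peng, T. Saranurak, A. Sidford, Z. Song, and D. Wang. Bipartite matching in nearly-linear time on moderately dense graphs. In \emph{FOCS}, 2020.

\bibitem[CKL+22]{CKL22} L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, and S. Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. In \emph{FOCS}, 2022.

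\bibitem[Edm65]{Edm65} J. Edmonds. Paths, trees, and flowers. \emph{Canadian Journal of Mathematics}, 17:449--467, 1965.

\bibitem[GT85]{GT85} H. N. Gabow and R. E. Tarjan. A linear-time algorithm for a special case of disjoint set union. \emph{Journal of Computer and System Sciences}, 30(2):209--221, 1985.

\bibitem[Li26]{Li26} J. Li. Balancing weights, directed sparsification, and augmenting paths. arXiv:2604.14633, 2026.

\bibitem[LLZ26]{LLZ26} G. Z. Li, J. Li, and J. Zhang. Maximum cardinality matching in $n^{2+o(1)}$ time. arXiv:2610.40591, 2026.

\bibitem[LST90]{LST90} J. K. Lenstra, D. B. Shmoys, and \'E. Tardos. Approximation algorithms for scheduling unrelated parallel machines. \emph{Mathematical Programming}, 46:259--271, 1990.

\bibitem[LT79]{LT79} T. Lengauer and R. E. Tarjan. A fast algorithm for finding dominators in a flowgraph. \emph{ACM Transactions on Programming Languages and Systems}, 1(1):121--141, 1979.

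\bibitem[MS04]{MS04} M. Mucha and P. Sankowski. Maximum matchings via Gaussian elimination. In \emph{FOCS}, 2004.

\bibitem[MV80]{MV80} S. Micali and V. V. Vazirani. An $O(\sqrt{|V|}\,|E|)$ algorithm for finding maximum matching in general graphs. In \emph{FOCS}, 1980.

\bibitem[OAI26]{OAI26} OpenAI. Almost-linear-time maximum-cardinality matching in general graphs. Preprint dated September 24, 2026. \url{https://github.com/openai/math}.

\bibitem[ST83]{ST83} D. D. Sleator and R. E. Tarjan. A data structure for dynamic trees. \emph{Journal of Computer and System Sciences}, 26(3):362--391, 1983.

\bibitem[SW19]{SW19} T. Saranurak and D. Wang. Expander decomposition and pruning: Faster, stronger, and simpler. In \emph{SODA}, 2019.

\bibitem[Wic26]{Wic26} A. Wice. Maximum flow and minimum-cost flow in near-linear time. arXiv:2612.21496, 2026.

\end{thebibliography}

\appendix

\section{Finding and Expanding Blossoms}

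A \emph{test} of two blossoms returns the smallest tight set containing both, or reports that there is none.

\begin{lemma}\label{lem:implement}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Start from a clean state. Consider a sequence of growths, insertions into $H$, and tests of the two blossoms of a bridge, in which every test except possibly the last is followed by its contraction. If $s$ arcs belong to $H$ at some time, the tests take $\tO(n+s)$ time in total.
\item Given a blossom $X$ and $v\in X$, a perfect matching of $X-v$ can be found in $\tO(\Delta|X|)$ time.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We keep a spanning forest of $\Gamma$ directed towards the free blossoms. A forest path can leave a tight set, or end in it, only at its single border blossom. So once the path meets a tight set, it stays inside until the border blossom and does not meet the set again afterwards.

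To test $X$ and $Y$, let $\pi$ be the forest path from $X$, and start with $U=\{X,Y\}$. At any time let $Z_0$ be the last blossom of $\pi$ that lies in $U$. Add to $U$ all blossoms of $\pi$ before $Z_0$. For each $Z\in U-Z_0$, report that there is no tight set if $Z$ is free, and otherwise add its out-neighbors to $U$. Return $U$ when nothing changes.

Suppose a tight set $U'$ contains $X$ and $Y$. It meets $\pi$ in a prefix that ends at its border blossom. By induction $U\subseteq U'$, and no member of $U-Z_0$ is in the border of $U'$. So the test returns a subset of $U'$. Conversely, the border of a returned set is contained in $\{Z_0\}$, so the set is tight. This proves correctness.

A contracted blossom inherits the parent of $Z_0$, and a grown blossom becomes a leaf. We store the forest without contracting it, and represent a contracted blossom by the representative of $Z_0$. By the first paragraph, $Z$ lies on $\pi$ exactly when its representative is an ancestor of that of $X$. Jump pointers decide this in $O(\log n)$ time, and a union-find structure identifies the current blossoms. A successful test reads only the arcs of captive vertices, which then leave $H$. The last test reads each arc at most once.

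(ii) At each contraction we store the graph on $U$ and its captive vertices, consisting of their arcs in $H$ and the bridge. We also store its near-perfect matching given by $\mu$. This graph is factor-critical by the proof of Lemma~\ref{lem:contract}. One augmenting-path search therefore gives a matching that misses only the member containing $v$, which we locate by an ancestor query in the tree of contractions. This fixes the vertex to be omitted from each blossom of $U$, and we recurse. The stored graphs within $X$ are edge-disjoint and have total size $O(\Delta|X|)$.
\end{proof}

\end{document}
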